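\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lemm}[teor]{Lemma}
\theoremstyle{definition}
\newtheorem{osse}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bu}{\bar u}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{Finite time blow-up for the 3D Cahn-Hilliard equation\\ with inertial term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In three dimensions, the Cahn-Hilliard equation with inertial term is known to have global regular
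solutions, for potentials of any polynomial growth, if the inertial coefficient is small compared with
a strong norm of the data. We prove that this restriction cannot be removed. For $f(u)=u^p-u$ with $p\ge11$
odd, for every inertial coefficient and in every smooth bounded domain, there are smooth solutions,
arbitrarily small in the energy norm at the initial time, which become unbounded in finite time.
Blow-up of strong solutions occurs for every energy supercritical exponent $p>5$ if one branch of the
potential is sufficiently stiffer than the other. The singularity is the collapse of a spherical droplet
of one phase inside the other.
\end{abstract}

{\bf AMS (MOS) subject classification:}~~35B44, 35C20, 35Q99, 82C26

\section{Introduction}

The separation of a binary mixture into two phases is classically described by the Cahn-Hilliard
equation \cite{CH}. To account for very fast spinodal decomposition, P.~Galenko and his coworkers
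\cite{GJ,GL} gave the diffusion flux a relaxation time $\epsilon>0$. This leads to
\begin{equation}\label{CHin}
 \epsilon u_{tt}+u_t-\Delta(-\Delta u+f(u))=0,
\end{equation}
where $u$ is the order parameter and $f$ is the derivative of a double-well potential. The energy is still a
Lyapunov functional, but the smoothing effect of the parabolic model is lost: \eqref{CHin} behaves like a
weakly damped Schr\"odinger equation. If $f$ grows like $|u|^p$, the energy critical exponent in
dimension three is $p=5$.

The one-dimensional problem is well understood \cite{D,GGMP,ZM}. In dimension two, Grasselli,
Schimperna and Zelik \cite{GSZ} proved well-posedness and constructed attractors for $f$ of cubic
growth and any $\epsilon$. They noted that in dimension three the smallness of $\epsilon$ appears to be
crucial. In that case, global solutions of bounded energy exist for any polynomial growth \cite{S,GSZ2}.
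Global regular solutions were obtained in \cite{GSSZ}, again for any polynomial growth, when
$\epsilon$ is small and a strong norm of the data is below a threshold depending on $\epsilon$.
For the Oono variant of \eqref{CHin} in $\RR^3$, Savostianov and Zelik \cite{SZ} removed all smallness
conditions when $p<5$. To our knowledge, it has not been decided in the literature whether a regular solution of
\eqref{CHin} with a coercive potential can develop a singularity.

We show that it can. For every $\epsilon>0$ and every smooth bounded domain $\Omega\subset\RR^3$, with
Dirichlet or no-flux boundary conditions, we construct solutions that blow up in $L^\infty$ in finite time.
The admissible nonlinearities include
\begin{align}
 \label{ex1} &f(u)=|u|^{p-1}u-u &&\text{for every }p\ge11,\\
 \label{ex2} &f(u)=cu^{11}+u^3-u &&\text{for every }c>0,\\
 \label{ex3} &f(u)=Ku_+^p-u_-^p-u &&\text{for every $p>5$, with $K\ge K_p$},
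\end{align}
where $u_\pm=\max\{\pm u,0\}$. The family \eqref{ex3} covers all energy supercritical growth rates.

The mechanism uses both phases. A ball of radius about $(T-t)^b$, $b<1/2$, where $u$ is large and negative,
is surrounded by a region where $u$ is large and positive. On each side the solution is close to a
self-similar solution of $\epsilon u_{tt}=\Delta f(u)$. The term $\Delta^2u$ matters only in an interface of width
$(T-t)^{1-b}$. There it produces a travelling kink, which acts as a subsonic shock without
dissipation. The picture is close to the collapse of a cavity in a liquid studied by Rayleigh \cite{Ra} and
Hunter \cite{Hu}.

Blow-up for defocusing supercritical equations was obtained by Tao \cite{Tao} for wave systems, and by
Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for the Schr\"odinger equation. See \cite{BCGS}
for the latter in low dimensions, and \cite{CIP,SWZ} for real-valued wave equations. From \cite{MRRS} we
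take the idea of a regime in which dispersion is of lower order. The profiles used there are smooth, while
ours has a jump, and the dispersive term selects the jump conditions. These are the conditions known for capillary phase
boundaries (see \cite{BG}). The selection of a similarity exponent at a sonic point goes back to Guderley \cite{Gu}
and Hunter \cite{Hu}. Inner and outer expansions to all orders are a standard tool for thin layers
(see, e.g., \cite{ABC}), and the construction backward from the blow-up time follows Merle \cite{Me}.
Collapsing layers were built for focusing equations in \cite{MRS,CGMN}. As in \cite{MRS}, we correct the
linearized energy by a localized momentum.

The plan of the paper is the following. The main result is stated in Section~\ref{secmain}. The
self-similar profile is found in Section~\ref{secprof}, and in Section~\ref{secapp} it is corrected to a
solution up to errors of infinite order. Section~\ref{seclin} contains the key estimate for the linearized
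problem. The exact solutions are obtained in Section~\ref{secexact}.

\section{Assumptions and main result}\label{secmain}

Let $\Omega\subset\RR^3$ be a smooth bounded domain, and let $A=-\Delta$ in $L^2(\Omega)$ with homogeneous
Dirichlet or Neumann conditions. We also allow $\Omega=\RR^3$. After rescaling time, \eqref{CHin} reads
\begin{equation}\label{CH}
 u_{tt}+\gamma u_t+A(Au+f(u))=0,
\end{equation}
with $\gamma=\epsilon^{-1/2}$. Any $\gamma\ge0$ is admitted below. A {\sl strong solution} on $[0,T)$ is a solution
\[
 u\in C^0([0,T);D(A^2))\cap C^1([0,T);D(A))\cap C^2([0,T);L^2(\Omega)).
\]
It satisfies $u=\Delta u=0$, or $\partial_nu=\partial_n\Delta u=0$, on $\partial\Omega$. We assume that
\begin{equation}\label{f1}
 f=f_0+P,\qquad f_0(s)=Ks_+^p-s_-^p,\qquad p>5,\quad K\ge1,
\end{equation}
where $P$ is a polynomial with
\begin{equation}\label{f2}
 P(0)=0,\qquad \deg P\le 5p/6.
\end{equation}
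Arbitrary positive coefficients of $s_+^p$ and $s_-^p$ reduce to \eqref{f1} by a substitution $u\mapsto cu$,
$c\ne0$. Note that $f\in C^5(\RR)$ and $f'\ge-\lambda_f$ for some $\lambda_f\ge0$. Since $f$ is locally
Lipschitz on $D(A)$, strong solutions are determined by their initial data.

\begin{teor}\label{main}
For every $p>5$ there is $K_p\ge1$, with $K_p=1$ if $p\ge11$, such that the following holds. Assume
\eqref{f1}-\eqref{f2} with $K\ge K_p$. Then there are exponents
\[
 \frac{2(p+1)}{5p-1}<b<\frac12,\qquad \alpha=\frac{2(1-b)}{p-1},
\]
and a bounded function $U$, negative on $[0,1)$ and positive on $(1,\infty)$, all depending only on $p$ and
$K$, with this property. For any $\gamma\ge0$, $x_0\in\Omega$ and $\varrho>0$, there are $T\in(0,\varrho)$ and a strong solution
$u$ of \eqref{CH} on $[0,T)$ such that
\begin{gather}
 \label{small}\|u(0)\|_{H^1}+\|u(0)\|_{L^{p+1}}+\|u_t(0)\|_{(H^1)'}\le\varrho,\\
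 \label{rate} c(T-t)^{-\alpha}\le\|u(t)\|_{L^\infty}\le C(T-t)^{-\alpha},\qquad 0\le t<T,\\
 \label{limit}\lim_{t\nearrow T}(T-t)^\alpha u\big(t,x_0+(T-t)^bx\big)=U(|x|),\qquad |x|\ne1,
\end{gather}
for some $c,C>0$. In the Neumann case the mass $\int_\Omega u$ is constant. If $f$ is a polynomial, then
$u\in C^\infty([0,T)\times\overline\Omega)$.
\end{teor}

Since $\alpha>1/(p-1)$, the blow-up is faster than the rate given by the scaling of \eqref{CH}.

We take $x_0=0$ and write $r=|x|$ and $\tau=T-t$. Constants $c,C>0$ may change from line to line,
$\lesssim$ denotes an inequality up to such a constant, and $\asymp$ a two-sided one. By $O(\tau^\infty)$ we mean
$O(\tau^N)$ for every $N$. We fix a smooth even cut-off $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in
$(-2,2)$. Finally, $F_0$ is the primitive of $f_0$ vanishing at $0$, and $[g]$ is the outer value minus the inner
value of $g$ at the interface.

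\section{The self-similar droplet}\label{secprof}

Set $a=2/(p-1)$ and $\beta_*=(5p-1)/(2p+2)\in(2,5/2)$. For $\beta\in[2,\beta_*]$ define
\begin{equation}\label{param}
 b=1/\beta,\qquad \kappa=a(\beta-1),\qquad \alpha=b\kappa=a(1-b),\qquad \nu=\beta+\kappa.
\end{equation}
Then $1/p<\kappa\le3/(p+1)$ and $2<\nu\le5/2$, with equalities only for $\beta=\beta_*$.

We first describe the interface. Since $K\ge1$, there is $m\in(0,1]$ with
\[
 Km^p=\frac{(p-1)+(p+1)m}{(p+1)+(p-1)m},
\]
and $m\le K^{-1/p}$. Put
\[
 S_-=\frac{p+1}2+\frac{(p-1)m}2,\quad S_+=\frac{p+1}2+\frac{p-1}{2m},\quad
 \Phi_-=-\Big(\frac{b^2S_-}p\Big)^{\frac1{p-1}},\quad \Phi_+=-m\Phi_-.
\]
Thus $S_->(p+1)/2>3$ and $S_+\ge p$. Direct substitution gives
\begin{equation}\label{maxwell}
 f_0'(\Phi_\pm)=b^2S_\pm,\qquad [f_0(\Phi)]=b^2[\Phi],\qquad
 [F_0(\Phi)]=\tfrac12\big(f_0(\Phi_+)+f_0(\Phi_-)\big)[\Phi].
\end{equation}
The function $f_0(s)-f_0(\Phi_-)-b^2(s-\Phi_-)$ has exactly two critical points. By \eqref{maxwell} it
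vanishes with positive slope at $\Phi_\pm$ and has zero integral between them. Hence there is a {\sl kink}
$\Phi\in C^7(\RR)$ with
\begin{equation}\label{kink}
 \Phi''=f_0(\Phi)-f_0(\Phi_-)-b^2(\Phi-\Phi_-),\qquad \Phi'>0,\quad \Phi(0)=0,\quad \Phi(\pm\infty)=\Phi_\pm .
\end{equation}
The limits are attained at the exponential rates $b\sqrt{S_\pm-1}>b$. We set
\[
 V_0=f_0'(\Phi),\qquad \calL=-\partial_z^2+V_0-b^2,\qquad\text{so that }\ \calL\Phi'=0 .
\]

Away from the interface we use the radial system $u_t=j_r+2j/r$, $j_t=\partial_rf_0(u)$. The functions
\begin{equation}\label{ssim}
 u_0=\tau^{-\alpha}U(\xi),\qquad j_0=\tau^{b-1-\alpha}J(\xi),\qquad \xi=r/\tau^b,
\end{equation}
solve it if
\begin{equation}\label{profile}
 \alpha U+b\xi U'=J'+2J/\xi,\qquad (1-b+\alpha)J+b\xi J'=f_0'(U)U'.
\end{equation}

\begin{teor}\label{teoprof}
For $p>5$ there is $K_p\ge1$, with $K_p=1$ if $p\ge11$, such that for $K\ge K_p$ the following holds.
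There are $\beta\in(2,\beta_*)$, $d_0\in(0,1)$ and analytic solutions $(U^-,J^-)$ on $[0,1+d_0]$ and $(U^+,J^+)$ on
$[1-d_0,\infty)$ of \eqref{profile} such that:
\begin{itemize}
\item[(a)] $U^-<0<U^+$, $U^\pm(1)=\Phi_\pm$ and $[J]=b[\Phi]$ at $\xi=1$.
\item[(b)] $U^-$ is even and $J^-$ is odd. The functions $\xi^\kappa U^+$ and $\xi^{\nu-1}J^+$ are analytic
in $\xi^{-\beta}$ up to $\xi=\infty$, where the first is positive. Moreover $-\xi (U^+)'/U^+<\kappa$.
\item[(c)] The function $D=b^2\xi^2-f_0'(U)$ is negative for $U=U^-$. For $U=U^+$ it has exactly one
zero $\xi_s$, and $\xi_s>1$, $D'(\xi_s)>0$.
\end{itemize}
\end{teor}

\begin{proof}
{\sl Step 1: reduction.} Let a dot denote $\xi\,d/d\xi$, and set
\[
 S=\frac{f_0'(U)}{b^2\xi^2},\qquad q=-\frac{\xi U'}U,\qquad y=\frac J{b\xi U}.
\]
Then \eqref{profile} is equivalent to $\dot y=\kappa-q-(3-q)y$ together with
\begin{equation}\label{yq}
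 (3-\nu)y=\kappa+(S-1)q .
\end{equation}
Differentiating \eqref{yq} and the definition of $S$, we get the planar system
\begin{equation}\label{planar}
 \dot S=-S\big(2+(p-1)q\big),\qquad (S-1)\dot q=H(S,q):=Sq(pq-1)-(\kappa-q)(\nu-q).
\end{equation}
Conversely, a solution of \eqref{planar} with $S>0$ and a choice of the sign of $U$ give a solution of \eqref{profile}.
The system is autonomous in $\log\xi$, so the value of $S$ at $\xi=1$ can be prescribed.

{\sl Step 2: the inner branch.} In the variables $(1/S,q)$ the origin is a saddle with eigenvalues $2$ and $-1$.
Its unstable manifold is an analytic curve $q=-\kappa\nu/(3S)+O(S^{-2})$. Along it $1/S$ is an analytic function of
$\xi^2$ with a simple zero. Thus $U$ and $J/\xi$ are analytic in $\xi^2$, and $y\to\kappa/3$ as $\xi\to0$.
For $S\ge(p+1)/2$ we have
\[
 H(S,0)<0,\qquad H(S,-a)=\frac a{p-1}\big((3p-1)S-(p+1)\beta^2\big)>0,
\]
because $3p-1>14>2\beta^2$. So the trajectory stays in the strip $-a<q<0$, where $\dot S<0$, and
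reaches $S=(p+1)/2$. We take $U=U^-<0$, normalize $S=S_-$ at $\xi=1$, and write $y=y_-(S)$ along this branch.

{\sl Step 3: the outer branch.} On $[1/p,\kappa]$ the function $H(S,\cdot)$ is increasing and changes sign. Let $q_s$ be
the zero of $H(1,\cdot)$ there. After multiplication of the vector field by $S-1$, the point $(1,q_s)$ is a
saddle, with eigenvalues $-(2+(p-1)q_s)<0<\partial_qH(1,q_s)$ and unstable direction $\{S=1\}$. Its stable
manifold is an analytic graph $q=q_+(S)$, solving
\begin{equation}\label{dqdS}
 \frac{dq}{dS}=-\frac{H(S,q)}{S(S-1)(2+(p-1)q)}.
\end{equation}
The signs of $H$ at $q=1/p$ and $q=\kappa$ show that $q_+$ extends to all $S>0$, with $1/p<q_+<\kappa$.
For $S\ge2$ we have $S\,dq_+/dS\le-c(pq_+-1)+C/S$, so
\begin{equation}\label{qinf}
 q_+(S)\to1/p\quad\text{as }S\to\infty .
\end{equation}
We take $U=U^+>0$, normalize $S=S_+$ at $\xi=1$, and write $y=y_+(S)$. Since $\dot S\le-2S$, the function $S$
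crosses $1$ once, transversally, and tends to $0$. This gives (c). With $\sigma=\sqrt S$ and $Z=\kappa-q$ we have
\[
 \dot\sigma=-\sigma(\beta-Z/a),\qquad (1-\sigma^2)\dot Z=-Z(\beta+Z)+\sigma^2q(pq-1).
\]
Hence $(\sigma,Z)\to0$ as $\xi\to\infty$. The linear part at the origin is $-\beta I$. By Poincar\'e's linearization
theorem \cite[Ch.~5]{Ar}, $\sigma$ and $Z$ are analytic functions of $\xi^{-\beta}$ vanishing at $0$. Since $Z$ is the
logarithmic derivative of $\xi^\kappa U^+$ and $(3-\nu)y=Z+Sq$, we obtain (b).

{\sl Step 4: the energy flux.} By \eqref{maxwell}, $U^\pm(1)=\Phi_\pm$. The condition $[J]=b[\Phi]$ reads
\begin{equation}\label{shoot}
 y_+(S_+)=y^\sharp:=1+\frac{1-y_-(S_-)}m .
\end{equation}
Both sides are continuous in $\beta\in[2,\beta_*]$. To locate $y^\sharp$, put $e=J^2/2+F_0(U)$ and
\[
 G=\xi^2\big(b\xi e-Jf_0(U)\big)=b^3\xi^5U^2\calG(S,y),\qquad
 \calG(S,y)=\frac{y^2}2-\frac{Sy}p+\frac S{p(p+1)}.
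\]
By \eqref{profile}, $G'=b(5-2\nu)\xi^2e$. Hence $\calG\ge0$ on the inner branch, with equality if $\beta=\beta_*$.
Since $\calG(S,S/p)<0$ for $S>2$, and $y_-<S/p$ for large $S$, we get $y_-(S_-)<S_-/p$.
The relations \eqref{maxwell} and $[J]=b[\Phi]$ imply $b[e]=[Jf_0(U)]$, that is,
\[
 \Phi_+^2\,\calG(S_+,y^\sharp)=\Phi_-^2\,\calG\big(S_-,y_-(S_-)\big).
\]
Moreover $m(y^\sharp-S_+/p)=S_-/p-y_-(S_-)>0$. Therefore
\begin{equation}\label{ybar}
 y^\sharp\ge\bar y(S_+),\quad\text{with equality if }\beta=\beta_*,\qquad
 \bar y(S):=\frac Sp\Big(1+\sqrt{1-\tfrac{2p}{(p+1)S}}\Big),
\end{equation}
where $\bar y$ is the larger root of $\calG(S,\cdot)$.

{\sl Step 5: shooting.} For $\beta=\beta_*$ we have $3-\nu=1/2$, so \eqref{yq} gives
$y_+(S_+)>2S_+/p>\bar y(S_+)=y^\sharp$. It remains to prove that
\begin{equation}\label{goal}
 y_+(S_+)<\bar y(S_+)\qquad\text{for }\beta=2 .
\end{equation}
Then \eqref{shoot} has a solution in $(2,\beta_*)$. From now on $\beta=2$, so that $\nu=p\kappa=2p/(p-1)$.

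By \eqref{qinf}, $py_+(S)/S\to(p-1)/(p-3)$ as $S\to\infty$, while $p\bar y(S)/S\to2$. The first limit is
smaller exactly when $p>5$. The function $y_+$ does not depend on $K$, and $S_+\to\infty$ as $K\to\infty$.
So \eqref{goal} holds for $K$ large.

Now let $p\ge11$ and $K\ge1$. Consider the curve $pq=1.4+x$, where $x=0.6/(S+1)$ and $S\ge1$. On it we have
$0<\nu-pq\le0.8-x$, $0<\nu-q\le2.1$ and $Sx\ge0.3$. Hence
\begin{align*}
 pH&\ge S(0.56+1.8x+x^2)-2.1(0.8-x)=0.56\,S-0.6+x(0.3+Sx)\\
 &\ge0.555(S-1)+\Big(0.005(S+1)+\frac{0.36}{S+1}-0.05\Big)>0.555(S-1).
\end{align*}
In particular $pq_s<1.7$, so $q_+$ starts below the curve. On the curve we also have
\[
 \frac{0.6}{(S+1)^2}\,S(S-1)\big(2+(p-1)q\big)\le\frac{0.6\cdot3.7}4\,(S-1)=0.555(S-1).
\]
By \eqref{dqdS}, $q_+$ cannot reach the curve as $S$ increases. Since $S_+\ge p\ge11$, we get
$pq_+(S_+)\le1.45$. Using $\nu\le2.2$ we conclude that
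\[
 \frac{p\,y_+(S_+)}{S_+}\le\frac{1.45+0.75/11}{0.8}<1.9<1+\sqrt{5/6}\le\frac{p\,\bar y(S_+)}{S_+}.
\]
This proves \eqref{goal}.
\end{proof}

From now on $\beta$ is fixed as in Theorem~\ref{teoprof}, and $U=U^\pm$ for $\pm(\xi-1)>0$.

\section{Approximate solutions}\label{secapp}

Given a decreasing radius $R(t)$, we define the width of the interface and the inner variable by
\begin{equation}\label{delta}
 \delta=-b/R'(t),\qquad \eta=\delta/R,\qquad z=(r-R)/\delta .
\end{equation}

\begin{teor}\label{teoapp}
For every small $r_1>0$ there are $R(t)$ and a radial function $\bu\in C^7$, defined for small $\tau>0$ and supported
in $\{r\le r_1\}$, with the following properties as $\tau\to0$.
\begin{itemize}
\item[(i)] $R=\tau^b(1+h)$, where $(\tau\partial_\tau)^ih\to0$ for all $i\ge0$.
\item[(ii)] $|\bu|\lesssim\tau^{-\alpha}$, and the $(t,x)$-derivatives of $\bu$ of order at most $7$ are $O(\tau^{-C})$. The residual
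\[
 E:=\bu_{tt}+\gamma\bu_t+\Delta(\Delta\bu-f(\bu))
\]
and its derivatives of order at most $3$ are $O(\tau^\infty)$, uniformly in $x$.
\item[(iii)] For $|r-R|\le R/4$ we have $\delta^a\bu=\Phi(z)+\Xi(t,z)$, with
$|\Xi|+\tau|\partial_t\Xi|\le C\eta(1+|z|)$.
\item[(iv)] For each $d>0$, on the set $|r-R|\ge dR$ we have
\[
 |\nabla\bu|\le C_d\,\tau^{-\alpha-b},\qquad |\partial_tf'(\bu)|\le C_d\,\tau^{-1}(1+|f'(\bu)|).
\]
\item[(v)] $\tau^\alpha\bu(t,\tau^bx)\to U(|x|)$ for $|x|\ne1$, $\int\bu_t\,dx\to0$, and
\[
 \limsup_{\tau\to0}\big(\|\bu\|_{H^1}+\|\bu\|_{L^{p+1}}+\|\bu_t\|_{H^{-1}(\RR^3)}\big)\le Cr_1^{c},
\]
with $c,C>0$ independent of $r_1$.
\end{itemize}
If $f$ is a polynomial, then $\bu$ is smooth and {\rm(ii)} holds for derivatives of all orders, with $C$ depending on the order.
\end{teor}

We first construct formal solutions of the radial system
\begin{equation}\label{sys}
 u_t=j_r+2j/r,\qquad j_t+\gamma j=\partial_r\big(f(u)-\Delta u\big),
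\end{equation}
which implies the differential equation in \eqref{CH}. Let $\lambda_1=1-2b$. Let $\Lambda$ be the set of finite sums
of the numbers $\lambda_1$, $1$ and $\alpha(p-i)$, $1\le i\le\deg P$, together with $0$. This set is locally finite.
By \eqref{f2} and $b>2/5$,
\begin{equation}\label{lam1}
 \alpha(p-i)>\alpha(p-1)/6=(1-b)/3>\lambda_1 .
\end{equation}
So $\lambda_1$ is the smallest positive element of $\Lambda$. A function of $\tau$ is said to be {\sl of order $\lambda$}
if it is $\tau^\lambda$ times a polynomial in $\log\tau$. We look for $h=\sum_{\lambda\in\Lambda\setminus\{0\}}h_\lambda$, with $h_\lambda$ of
order $\lambda$. By \eqref{delta},
\begin{equation}\label{deltah}
 \delta=\tau^{1-b}(1+h+\beta\tau h_\tau)^{-1}.
\end{equation}

\subsection*{The outer expansion}

Consider the overlapping regions
\[
 \Gamma_-=\{\tau>0,\ r\le(1+d_0)\tau^b\},\qquad \Gamma_+=\{\tau\ge0,\ r>0,\ r\ge(1-d_0)\tau^b\}.
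\]
Put $\rho=\tau$ on $\Gamma_-$ and $\rho=r^\beta$ on $\Gamma_+$. A {\sl term of degree $\mu$} is a finite sum of functions
$\rho^\mu(\log\rho)^iG$. On $\Gamma_-$, $G$ is an analytic function of $\xi\in[0,1+d_0]$, even for scalar quantities
and odd for fluxes. On $\Gamma_+$, $G$ is an analytic function of $\tau/r^\beta\in[0,(1-d_0)^{-\beta}]$. In particular,
terms on $\Gamma_+$ are smooth up to $\tau=0$. By Theorem~\ref{teoprof}(b), the functions $u_0^\pm$, $j_0^\pm$ given by
\eqref{ssim} are terms of degrees $-\alpha$ and $b-1-\alpha$.

We insert in \eqref{sys} series $u^\pm=\sum_{\lambda\in\Lambda} u^\pm_\lambda$ and $j^\pm=\sum_{\lambda\in\Lambda} j^\pm_\lambda$ of terms of degrees
$\lambda-\alpha$ and $\lambda+b-1-\alpha$, and we expand $f_0$ around $u_0^\pm\neq0$. Compared with the leading terms, the damping,
the term $\Delta u$ and the monomial $u^i$ of $P$ raise the degree by $1$, $2\lambda_1$ and $\alpha(p-i)$, respectively. So
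for $\lambda>0$ the pair $(w,k)=(u_\lambda^\pm,j_\lambda^\pm)$ must solve
\begin{equation}\label{outer}
 w_t=k_r+2k/r,\qquad k_t-\partial_r\big(f_0'(u_0^\pm)w\big)=G^\pm\qquad\text{in }\Gamma_\pm,
\end{equation}
where $G^\pm$ is a term of degree $\lambda+b-2-\alpha$ determined by the lower orders.

The matching will prescribe $\delta^au^\pm(t,R)$ and $\delta^{1+a}[j](t,R)$. By \eqref{deltah}, the parts of order $\lambda$
of these series equal, up to quantities determined by the lower orders,
\begin{equation}\label{traces}
\begin{split}
 B_\pm&=\tau^\alpha w^\pm+(U^\pm)'(1)h_\lambda-a\Phi_\pm(1+\beta\tau\partial_\tau)h_\lambda,\\
 B_0&=\tau^{1-b+\alpha}[k]+[J']h_\lambda-(1+a)[J](1+\beta\tau\partial_\tau)h_\lambda .
\end{split}
\end{equation}
Here $w^\pm$ and $k^\pm$ are evaluated at $r=\tau^b$.

\begin{lemm}\label{lemout}
Let $G^\pm$ be flux terms of degree $\lambda+b-2-\alpha$, and let $B_+,B_-,B_0$ be given functions of order $\lambda$.
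Then \eqref{outer}-\eqref{traces} has a solution with $w^\pm$, $k^\pm$ terms of degrees $\lambda-\alpha$,
$\lambda+b-1-\alpha$, and $h_\lambda$ of order $\lambda$.
\end{lemm}

\begin{proof}
Suppose first that the data contain no logarithms. Multiply $G^\pm$ by $\rho^{\mu-\lambda}$ and the $B$'s by
$\tau^{\mu-\lambda}$, where $\mu\in\mathbb C$. We look for
\[
 w=\tau^{\mu-\alpha}Y_1(\xi),\qquad k=\tau^{\mu+b-1-\alpha}Y_2(\xi),\qquad h_\lambda=\tau^\mu\hat h,
\]
and claim that there is a solution depending meromorphically on $\mu$. The lemma then follows by taking
residues and real parts, since $\rho^\lambda(\log\rho)^i$ is the residue at $\mu=\lambda$ of $i!\,(\mu-\lambda)^{-i-1}\rho^\mu$.

With $V=f_0'(U^\pm)$, equations \eqref{outer} become
\begin{equation}\label{ODE}
 \begin{pmatrix}b\xi&-1\\-V&b\xi\end{pmatrix}Y'
 =\begin{pmatrix}\mu-\alpha&2/\xi\\V'&\mu-1+b-\alpha\end{pmatrix}Y+\begin{pmatrix}0\\ \hat G\end{pmatrix},
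\end{equation}
where $\hat G$ is analytic in $\xi$ and entire in $\mu$. The determinant of the matrix on the left is $D$. We use the
Frobenius theory of regular singular points \cite[Ch.~4]{CL}.

At $\xi=0$ the system has the form $\xi Y'=M(\xi)Y+g$, with $M(0)=\mathrm{diag}(0,-2)$ and $g(0)=0$. So its analytic solutions
form a line parametrized by $Y_1(0)$, and they are entire in $\mu$. By uniqueness they have the right parity. They
extend to $[0,1+d_0]$.

At $\xi_s$ the system has the form $(\xi-\xi_s)Y'=M(\xi)Y+g$. The range of $M(\xi_s)$ and the vector $g(\xi_s)$ lie in one
line, namely the range of the adjugate of the matrix on the left of \eqref{ODE}. So the eigenvalues of $M(\xi_s)$ are $0$ and
its trace, which is
\[
 e(\mu)=-1+\frac{b\xi_s(2\mu-2\alpha-1+5b)}{D'(\xi_s)}.
\]
If $e(\mu)\notin\{0,1,2,\dots\}$, the equation $M(\xi_s)Y(\xi_s)=-g(\xi_s)$ has a line of solutions, and each of them determines a
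convergent power series solution. A particular solution and a nonzero homogeneous one can be chosen holomorphic in $\mu$
outside this discrete set, and meromorphic in $\mathbb C$. They extend to $[1-d_0,\infty)$. They give terms on $\Gamma_+$, because in the
variable $\tau/r^\beta$ the point $0$ is a regular point of the system.

We are left with two free constants and $\hat h$, and \eqref{traces} is a $3\times3$ linear system for them with
meromorphic coefficients. It suffices to show that its determinant is not zero at $\mu_*=\alpha-3b$, where $e(\mu_*)<-1$.

Consider a solution of the homogeneous problem at $\mu_*$. The first equation in \eqref{ODE} says that
$\xi^2(b\xi Y_1-Y_2)$ is constant on each side. On the inner side the constant is zero. By \eqref{profile} and $[J]=b[\Phi]$
we have $[J'-bU']=b(\kappa-2)[\Phi]$. Also $1+\beta\mu_*=\kappa-2$. So $B_0-b(B_+-B_-)=0$ reduces to $[Y_2-bY_1]=0$.
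Thus $Y_2=b\xi Y_1$ on both sides, and the second equation becomes
\[
 (DY_1)'=-b(1+b)\xi Y_1 .
\]
Hence $|DY_1|^2$ is nondecreasing where $D<0$. It vanishes at $\xi_s$, so $Y^+\equiv0$. Now $B_+=0$ gives
\[
 \big(a(2-\kappa)+(U^+)'(1)/\Phi_+\big)\hat h=0 .
\]
The coefficient is positive, since $-(U^+)'(1)/\Phi_+<\kappa=a(\beta-1)$ and $\nu<3$. So $\hat h=0$. Then $B_-=0$ gives
$Y_1^-(1)=0$, and by the same monotonicity $Y^-\equiv0$.
\end{proof}

\subsection*{The inner expansion}

Set $u=\delta^{-a}\sU(t,z)$ and $j=\delta^{-1-a}\sJ(t,z)$. With $P_\delta(s)=\delta^{ap}P(\delta^{-a}s)$ and
$r=R+\delta z$, system \eqref{sys} becomes
\begin{equation}\label{inner}
\begin{split}
 \partial_z(b\sU-\sJ)&=-\delta^2\sU_t+\delta\delta'(a+z\partial_z)\sU+\frac{2\delta}r\sJ,\\
 \partial_z\big(b\sJ-f_0(\sU)+\sU_{zz}\big)&=-\delta^2(\sJ_t+\gamma\sJ)+\delta\delta'(1+a+z\partial_z)\sJ
 +\partial_z\Big(P_\delta(\sU)-\frac{2\delta}r\sU_z\Big).
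\end{split}
\end{equation}
By \eqref{deltah} and \eqref{lam1}, every term on the right raises the order by at least $\lambda_1$.

Let $\calP^n$ be the algebra of functions $g\in C^n(\RR)$ for which there are polynomials $\Pi^\pm g$ such that
$g-\Pi^\pm g$ and its first $n$ derivatives are $O(|z|^Ce^{-b|z|})$ as $z\to\pm\infty$. We look for series
$\sU=\sum\sU_\lambda$ and $\sJ=\sum\sJ_\lambda$, whose terms are of order $\lambda$ with coefficients in $\calP^7$, such that
\[
 \sU_0=\Phi,\qquad \sJ_0=J^-(1)+b(\Phi-\Phi_-),\qquad \sU_\lambda|_{z=0}=0 .
\]
By \eqref{kink}, \eqref{inner} holds at order $0$. The last condition gives $\sU_\lambda/\Phi\in\calP^6$. So
\begin{equation}\label{binom}
 f_0(\sU)=f_0(\Phi)\,(\sU/\Phi)^p
\end{equation}
can be expanded to all orders by the binomial series, with coefficients in $\calP^5$, although $f_0$ may have limited
smoothness at $0$. At order $\lambda>0$ we get
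\begin{equation}\label{innerlin}
 \partial_z(b\sU_\lambda-\sJ_\lambda)=g_1,\qquad \partial_z\big(b\sJ_\lambda-V_0\sU_\lambda+\partial_z^2\sU_\lambda\big)=g_2,
\end{equation}
where $g_1\in\calP^6$ and $g_2\in\calP^4$ are determined by the terms of $\sU,\sJ,h$ of lower order.

\begin{lemm}\label{lemin}
System \eqref{innerlin} has a solution in $\calP^7\times\calP^7$ with $\sU_\lambda(0)=0$. It is unique up to adding a
constant to $\sJ_\lambda$.
\end{lemm}

\begin{proof}
Eliminating $\sJ_\lambda$, we get $\calL\sU_\lambda=g+c_*$, where $g=-\int_0^z(bg_1+g_2)\in\calP^5$ and $c_*$ is a constant.
The necessary condition $\int(g+c_*)\Phi'=0$ determines $c_*$. The limit operators $-\partial_z^2+b^2(S_\pm-1)$ are invertible on
polynomials. So, after subtracting from $\sU_\lambda$ a smooth function that is a polynomial near each end, the right hand side
is $O(|z|^Ce^{-b|z|})$ and still orthogonal to $\Phi'$. Since $b<b\sqrt{S_\pm-1}$, variation of constants gives a solution with
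the same decay. The polynomially bounded elements of $\ker\calL$ are the multiples of $\Phi'$, and $\Phi'(0)>0$.
\end{proof}

\begin{lemm}\label{lemformal}
There are series $h$, $(u^\pm,j^\pm)$ and $(\sU,\sJ)$ as above which solve \eqref{sys} and \eqref{inner} and satisfy
\begin{equation}\label{match}
 \Pi^\pm\sU=\sU^\pm:=\delta^au^\pm(t,R+\delta z),\qquad \Pi^\pm\sJ=\sJ^\pm:=\delta^{1+a}j^\pm(t,R+\delta z).
\end{equation}
Here the right hand sides are expanded by Taylor's formula at $\xi=1$. Moreover, $\tau^{-\lambda_1}\sU_{\lambda_1}$ does not depend on $\tau$.
\end{lemm}

\begin{proof}
At order $0$, \eqref{match} is Theorem~\ref{teoprof}(a). Suppose that everything holds at the orders below $\lambda$.
Lemma~\ref{lemin}, applied to the coefficient of each power of $\log\tau$, gives $(\sU_\lambda,\sJ_\lambda)$. By Lemma~\ref{lemout} we
then solve \eqref{outer}, and find $h_\lambda$, so that at $z=0$
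\[
 \sU^\pm_\lambda=\Pi^\pm\sU_\lambda,\qquad \sJ^+_\lambda-\sJ^-_\lambda=\Pi^+\sJ_\lambda-\Pi^-\sJ_\lambda .
\]
After adding to $\sJ_\lambda$ a function of $\tau$ of order $\lambda$, \eqref{match} holds at order $\lambda$ for $z=0$.

System \eqref{inner} is \eqref{sys} in other variables, so $(\sU^\pm,\sJ^\pm)$ solves it up to order $\lambda$ included. So does
$(\Pi^\pm\sU,\Pi^\pm\sJ)$, since $\Pi^\pm$ respects products and derivatives. The two series agree below order $\lambda$.
Their difference at order $\lambda$ is therefore a polynomial solution of \eqref{innerlin} with $g_1=g_2=0$ and with
$b^2S_\pm$ in place of $V_0$. As $S_\pm\ne1$, it is constant in $z$, hence zero.

Finally, at order $\lambda_1$ the functions $g_1,g_2$ involve only leading terms and contain no logarithms. The last
assertion follows from the uniqueness in Lemma~\ref{lemin}.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{teoapp}.}~~{\sl Step 1: summation.} Let $\Theta$ be smooth, with $\Theta=0$ for $z\le1$ and
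$\Theta=1$ for $z\ge2$. By \eqref{match}, the functions
\[
 v_\lambda=\sU_\lambda-\Theta(z)\sU^+_\lambda-\Theta(-z)\sU^-_\lambda
\]
decay exponentially in $z$, and they vanish at $z=0$. We sum the series $u^\pm$, $h$ and $v=\sum v_\lambda$ by Borel's
method. That is, the term with index $\lambda>0$ is multiplied by $\chi(\rho/\rho_\lambda)$, or by $\chi(\tau/\rho_\lambda)$ for $h$ and $v$,
where $\rho_\lambda\to0$ fast enough. We keep the same names for the sums. Given $N$ and a number of derivatives, $u^\pm$
differs from its sufficiently long partial sums by $O(\rho^N)$, together with these derivatives. The same holds for $h$ with
$O(\tau^N)$, and for $v$ with $O(\tau^Ne^{-b|z|/2})$ and at most seven derivatives in $z$. This gives (i). Define
\[
 u^\flat=\Theta(z)u^++\Theta(-z)u^-+\chi\big(4(r-R)/R\big)\,\delta^{-a}v(\tau,z).
\]

The residual of $u^\pm$ is $O(\rho^\infty)$ with all its derivatives. For $|z|\ge\log^2\tau$, the contribution of $v$ is
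$O(\tau^\infty)$. For $|z|\le\log^2\tau$, powers of $z$ cost only powers of $|\log\tau|$. There, by Taylor's formula, $\delta^au^\flat$ has the
asymptotic expansion $\sum\sU_\lambda$ in $C^7$. It vanishes at $z=0$, so \eqref{binom} gives the expansion of $f_0(\delta^au^\flat)$ in $C^5$.
These expansions can be differentiated in $\tau$ at fixed $z$. By Lemma~\ref{lemformal}, the residual of $u^\flat$ is then
$O(\tau^\infty)$ in $C^3$ on $\{r\le2\tau^b\}$. On $\{r\ge2\tau^b\}$ we have $u^\flat=u^+$, and the residual is $O(r^\infty)$ with all its derivatives.

{\sl Step 2: the far field.} Take $r_1$ so small that $u^+>0$ for $r\le r_1$. Let $\zeta(r)=\zeta_0(r/r_1)$, where $\zeta_0$ is smooth,
equals $1$ on $[0,1/2]$, is positive on $[0,1)$, equals $e^{-1/(1-s)}$ for $s<1$ near $1$, and vanishes for $s\ge1$. On $0<r<r_1$ we solve
the equation by a formal series $\sum_{i\ge0}\hat u_i(r)\tau^i$, starting from
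\[
 \hat u_0=\zeta u^+|_{\tau=0},\qquad \hat u_1=\zeta\,\partial_\tau u^+|_{\tau=0}+\varphi .
\]
Here $\varphi$ is smooth, supported in $[r_1/4,r_1/2]$, and chosen so that $\int\hat u_1\,dx=0$. Since $|\partial_\tau u^+|\lesssim r^{-\nu}$, we
can take $|\varphi|\lesssim r_1^{-\nu}$. The other coefficients are given by
\[
 (i+1)(i+2)\hat u_{i+2}=\gamma(i+1)\hat u_{i+1}-\Delta^2\hat u_i+\Delta f_i ,
\]
where $f_i$ is the coefficient of $\tau^i$ in $f(\sum\hat u_l\tau^l)$. It is well defined because $\hat u_0>0$.

Two facts follow by induction on $i$. First, near $r_1$, each derivative of $\hat u_i/\zeta$ grows at most like a power of
$(r_1-r)^{-1}$. Second, the difference $\tilde v_i$ between $\hat u_i$ and the $i$-th Taylor coefficient of $\zeta u^+$ is flat at $r=0$.
Indeed, near $r=0$ the Taylor coefficients of $u^+$ satisfy the same recursion up to flat errors, while they, $1/\hat u_0$ and all their
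derivatives grow at most like powers of $1/r$.

So each $\tilde v_i$ extends to a smooth function on $\RR^3$, supported in $\{r\le r_1\}$. By Borel's lemma there is a smooth radial
$\tilde v(\tau,x)$, with the same support, having these Taylor coefficients at $\tau=0$. It is flat at $(0,0)$. We set
\[
 \bu=\zeta u^\flat+\Big(1-\chi\big(r/(2\tau^b)\big)\Big)\tilde v .
\]

For $r\le2\tau^b$ we have $\bu=u^\flat$. On $\{2\tau^b\le r\le r'\}$, with any fixed $r'<r_1$, the residual is smooth up to $\tau=0$. All its
derivatives are $O(r^\infty)$ and vanish at $\tau=0$. By Taylor's formula in $\tau$, they are $O(\tau^\infty)$.
Near $r_1$, fix $N$. Where $\zeta\le\tau^N$, all derivatives of $\bu$ are $O(\tau^{N/2})$, and so $E=O(\tau^{N/2})$ in $C^3$.
Where $\zeta\ge\tau^N$, we have $(r_1-r)^{-1}\lesssim N|\log\tau|$. There $\bu/\hat u_0$ has the asymptotic expansion
$\sum\tau^i\hat u_i/\hat u_0$, whose coefficients and their derivatives are bounded by powers of $|\log\tau|$. So $\bu>0$, the formal
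expansion of $f(\bu)$ is valid, and $E=O(\tau^\infty)$ in $C^3$. This proves (ii). If $f$ is a polynomial, all the inner terms
belong to every $\calP^n$, and no restriction on the number of derivatives is needed.

{\sl Step 3: the remaining properties.} We have $\eta\asymp\tau^{\lambda_1}$. For $|r-R|\le R/4$ and $\pm z\ge0$, the mean value theorem gives
\[
 \delta^au^\pm(t,R+\delta z)=\delta^au^\pm(t,R)+O(\eta|z|).
\]
By \eqref{match} and the last assertion of Lemma~\ref{lemformal}, the terms of order $\lambda_1$ of $\delta^au^\pm(t,R)$ and of $v$ contain no
logarithms. So $\delta^au^\pm(t,R)=\Phi_\pm+O(\eta)$ and $v=v_0+O(\eta)$. The three error terms keep their size when $\tau\partial_t$ is applied at
fixed $z$. This proves (iii).

Let $|r-R|\ge dR$. For $r$ below a small constant we have $|\bu|\asymp\rho^{-\alpha}$, $|\nabla\bu|\lesssim\rho^{-\alpha-b}$ and
$|\bu_t|\lesssim\rho^{-\alpha-1}$, with $\rho\gtrsim\tau$. For the other values of $r$, $\bu$ is bounded in $C^1$. This gives (iv).

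The first limit in (v) is clear. With constants independent of $r_1$, we have $|u^\flat|\lesssim r^{-\kappa}$ and
\[
 |\nabla u^\flat|\lesssim r^{-\kappa-1}+\delta^{-a-1}e^{-c|z|},\qquad
 |u^\flat_t|\lesssim r^{-\nu}+\delta^{-a-2}e^{-c|z|},
\]
where the exponential terms are present only for $|r-R|\le R/2$. The last term has integral $O(R^{3-\nu})$, so
$\int\bu_t\to-\int\hat u_1=0$. As $\tau\to0$, the correction containing $\tilde v$ and its gradient tend to $0$ uniformly, and its time
derivative tends to $-\varphi$. Hence
\[
 \|\bu\|_{L^{p+1}}^{p+1}\lesssim r_1^{3-\kappa(p+1)}+o(1),\qquad
 \|\bu\|_{H^1}^2\lesssim r_1^{1-2\kappa}+R^{3-\nu-\kappa}+o(1).
\]
Finally, $\bu_t$ is the divergence of the radial field $\bar\jmath=r^{-2}\int_0^r\bu_t\,s^2ds$. For small $\tau$ we have
$|\bar\jmath|\lesssim r^{-2}\min\{r,r_1\}^{3-\nu}$, so $\|\bu_t\|^2_{H^{-1}}\lesssim r_1^{5-2\nu}$. All these exponents are positive because
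$\beta<\beta_*$.\qed

\section{The linearized problem}\label{seclin}

Fix $r_1$ so that $\{r\le r_1\}\subset\Omega$, and consider
\begin{equation}\label{lin}
 w_t=-A\psi+G_1,\qquad \psi_t+\gamma\psi=Aw+f'(\bu)w+G_2 .
\end{equation}
We write $Z=(w,\psi)$ and $G=(G_1,G_2)$, and we denote by $\|\cdot\|_n$ the norm of $H^n(\Omega)^2$. No symmetry is assumed on $Z$.

\begin{teor}\label{teolin}
There are $M,\tau_0>0$ with the following property. Let $I=[t_0,t_1]\subset[T-\tau_0,T)$. Let
$Z\in C^0(I;D(A)^2)\cap C^1(I;L^2(\Omega)^2)$ solve \eqref{lin}, with $Z(t_1)=0$ and $G\in C^0(I;D(A)^2)$. Assume that
\[
 \|G\|_1\le\tau^M\|Z\|_1+g(\tau),\qquad\text{where } g(\tau)=O(\tau^\infty).
\]
Then $\|Z\|_1\le C_N\tau^N$ on $I$ for every $N$. The constants $C_N$ depend on $g$, but not on $I$ or $Z$.
\end{teor}

The natural energy of \eqref{lin} only gives the growth rate $\delta^{-2}$, whereas we need the rate $1/\tau$. To reach it
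we work in a frame that follows both the position and the width of the kink. In this frame the energy degenerates along the
translation mode $\Phi'$. The next lemma shows that a weak norm of $\psi$ controls this mode, because $\psi$ jumps across a displaced kink.

\begin{lemm}\label{lem1d}
There are $C,L_0>0$ such that, for $L\ge L_0$ and $w,\psi\in H^1(-L,L)$,
\begin{multline*}
 \int_{-L}^L\Big((1+|z|)(w^2+w_z^2+\psi_z^2)+|w\psi|\Big)dz\\
 \le CL\int_{-L}^L\Big((\psi_z-bw)^2+w_z^2+(V_0-b^2)w^2+L^{-2}\psi^2\Big)dz .
\end{multline*}
\end{lemm}

\begin{proof}
All norms are taken on $(-L,L)$. Write $w=\theta\Phi'+w^\perp$ with $w^\perp(0)=0$, and set
\[
 \mathcal B(w)=\int_{-L}^L\big(w_z^2+(V_0-b^2)w^2\big),\qquad \mathcal D=\|w^\perp\|_{H^1}^2+\|\psi_z-bw\|_{L^2}^2 .
\]
On each half-line, the Dirichlet realization of $\calL$ is nonnegative, because $\Phi'>0$. Its essential spectrum is positive,
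and $0$ is not an eigenvalue since $\Phi'(0)\ne0$. So its quadratic form is coercive in $H^1$. Moreover, $V_0-b^2\ge c$ for $|z|\ge L/3$.
Take a partition $\chi_1^2+\chi_2^2=1$ varying on $L/3\le|z|\le2L/3$. It produces errors $O(L^{-2})\|w^\perp\|^2_{L^2}$, so we get
$\mathcal B(w^\perp)\ge c\|w^\perp\|^2_{H^1}$ for large $L$. Since $\calL\Phi'=0$, the difference $\mathcal B(w)-\mathcal B(w^\perp)$ consists of exponentially
small boundary terms. Therefore
\begin{equation}\label{gap}
 \mathcal B(w)+\|\psi_z-bw\|^2_{L^2}\ge c\,\mathcal D-Ce^{-cL}\theta^2 .
\end{equation}

Next, write $\psi=b\theta\Phi+\psi^\perp$. Then $\psi^\perp_z=(\psi_z-bw)+bw^\perp$, so $|\psi^\perp-\psi^\perp(0)|^2\lesssim L\mathcal D$.
Since $\Phi_+\ne\Phi_-$,
\[
 L\big(\theta^2+\psi^\perp(0)^2\big)\lesssim\|b\theta\Phi+\psi^\perp(0)\|^2_{L^2}\lesssim\|\psi\|^2_{L^2}+L^2\mathcal D .
\]
Hence
\begin{equation}\label{theta}
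 \theta^2+\|\psi\|_{L^\infty}^2\lesssim L\mathcal D+L^{-1}\|\psi\|^2_{L^2}.
\end{equation}
By \eqref{gap} and \eqref{theta}, for large $L$ the integral on the right in the statement is at least
$c(\mathcal D+L^{-2}\|\psi\|^2_{L^2})$. The integral on the left is at most $C(L\mathcal D+\theta^2+\|\psi\|^2_{L^\infty})$. We conclude by \eqref{theta}.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{teolin}.}~~{\sl Step 1: the functional.} By Theorem~\ref{teoapp}(i),
\[
 R\asymp\tau^b,\qquad \delta R\asymp\tau,\qquad |\delta'/\delta|\lesssim\tau^{-1},\qquad |(\delta'/\delta)'|\lesssim\tau^{-2}.
\]
Set $V=f'(\bu)+\lambda_f+1$, so that $1\le V\lesssim\delta^{-2}$. By Theorem~\ref{teoapp}(iii) and \eqref{lam1}, for $|r-R|\le R/4$ we have
\begin{equation}\label{Vstr}
 V=\delta^{-2}\big(V_0(z)+V_1(t,z)\big),\qquad |V_1|+\tau|\partial_tV_1|\lesssim\eta(1+|z|).
\end{equation}
For $d\in(0,1/8)$, to be chosen, let $\calS=\{|r-R|\le dR\}$ and $\calS'=\{dR<|r-R|<2dR\}$. Put
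\[
 X=\chi\Big(\frac{r-R}{dR}\Big)(R'+\delta'z)\frac xr,\qquad \omega=\frac12\dive X,\qquad
 e=|\nabla w|^2+|\nabla\psi|^2+Vw^2 .
\]
Our functional is
\[
 \calQ=\calQ_0+M_0R^{-2}\int_\Omega\psi^2,\qquad
 \calQ_0=\frac12\int_\Omega e+\int_\Omega w\,(X\cdot\nabla\psi+\omega\psi),
\]
with $M_0$ large. To estimate it, let $\nabla_\perp$ be the tangential gradient and set
\begin{align*}
 e_*&=w_r^2+\psi_r^2+\delta^{-2}V_0(z)w^2+2R'w\psi_r,\\
 \calK&=\int_{\calS}\big(e_*+(dR)^{-2}\psi^2\big)\frac{R^2}{r^2}\,dx,\\
 \calE&=\int_{\calS}\Big(\eta(1+|z|)\big(w_r^2+\psi_r^2+\delta^{-2}w^2\big)+(\delta R)^{-1}|w\psi|\Big)dx .
\end{align*}
We apply Lemma~\ref{lem1d} on each ray, with $L=d/\eta$, and integrate over the directions. Since $R'=-b/\delta$, for small $\tau$ we obtain
\begin{equation}\label{EK}
 \calE\le C_1d\,\calK,
\end{equation}
with $C_1$ independent of $d$. In particular $\calK\ge0$. Finally, let
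\[
 \calN=\calK+\int_{\calS}\big(|\nabla_\perp w|^2+|\nabla_\perp\psi|^2\big)+\int_{\Omega\setminus\calS}e+R^{-2}\int_\Omega\psi^2 .
\]

{\sl Step 2: coercivity.} On $\calS$ we have \eqref{Vstr} and, with constants independent of $d$,
\[
 |\delta'z|\lesssim\delta^{-1}\eta|z|,\qquad |\omega|\lesssim(\delta R)^{-1},\qquad |R^2/r^2-1|\lesssim\eta|z| .
\]
So the contribution of $\calS$ to $2\calQ_0$, without the tangential derivatives, differs from $\int_{\calS}e_*R^2r^{-2}$ by at
most $C_2\calE$, with $C_2$ independent of $d$. On $\calS'$, for small $\tau$, we have $V\ge\delta^{-2}(3b^2-Cd)$ and $|X|\le\delta^{-1}(b+Cd)$.
We fix $d$ so small that $C_1C_2d\le1/2$ and $|X|^2\le V/2$ on $\calS'$. On $\calS'$ we use
$|\omega w\psi|\le Vw^2/100+CR^{-2}\psi^2$. Taking $M_0$ large, we get
\begin{equation}\label{coerc}
 \calQ\ge c\,\calN .
\end{equation}
By \eqref{EK} we also have
\begin{equation}\label{crude}
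 \int_\Omega e+\int_{\calS\cup\calS'}\delta^{-2}w^2\lesssim\eta^{-1}\calN,\qquad \int_\Omega w^2\lesssim\calN,\qquad
 \|Z\|_1^2\lesssim\eta^{-1}\calN .
\end{equation}

{\sl Step 3: the time derivative.} Consider first the contribution of the principal part $w_t=-A\psi$, $\psi_t=Aw+Vw$.
The operator $Y=X\cdot\nabla+\omega$ is skew-symmetric and has compactly supported coefficients. For $\phi\in H^2$, integration by parts gives
\[
 \int\Delta\phi\,Y\phi=-\int\nabla X(\nabla\phi,\nabla\phi)+\frac12\int\Delta\omega\,\phi^2,\qquad
 -\int V\phi\,Y\phi=\frac12\int(X\cdot\nabla V)\phi^2 .
\]
Hence
\begin{equation}\label{ident}
\begin{split}
 \frac{d\calQ_0}{dt}={}&\int\Big(\frac12(V_t+X\cdot\nabla V)w^2-\nabla X(\nabla w,\nabla w)-\nabla X(\nabla\psi,\nabla\psi)+wX_t\cdot\nabla\psi\Big)\\
 &+\int\Big(\omega_tw\psi+\frac12\Delta\omega\,(w^2+\psi^2)\Big).
\end{split}
\end{equation}
We have $|\omega_t|\lesssim\tau^{-1}(\delta R)^{-1}$ and $|\Delta\omega|\lesssim\tau^{-1}R^{-2}$, and $\omega$ is supported in $\calS\cup\calS'$.
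So the second integral is $O(\tau^{-1})(\calE+\calN)$.

Outside $\calS$, Theorem~\ref{teoapp}(iv) and $V\asymp\delta^{-2}$ on $\calS'$ give
\[
 |V_t|+|X\cdot\nabla V|\lesssim\tau^{-1}V,\qquad |\nabla X|\lesssim\tau^{-1},\qquad |X_t|\lesssim\tau^{-1}V^{1/2}.
\]
There the first integrand in \eqref{ident} is $O(\tau^{-1})e$.

On $\calS$ we have $(\partial_t+X\cdot\nabla)z=0$ and $R''=-(\delta'/\delta)R'$. Together with \eqref{Vstr}, this gives
\begin{align*}
 V_t+X\cdot\nabla V&=-2\frac{\delta'}\delta\,\delta^{-2}V_0+O\big(\tau^{-1}\delta^{-2}\eta(1+|z|)\big),\\
 X_t&=\Big(-2\frac{\delta'}\delta R'+O\big(\tau^{-1}\delta^{-1}\eta|z|\big)\Big)\frac xr,\\
 \nabla X(\nabla\phi,\nabla\phi)&=\frac{\delta'}\delta\,\phi_r^2+O(\tau^{-1})|\nabla_\perp\phi|^2 .
\end{align*}
The leading terms recombine exactly into $-(\delta'/\delta)e_*$. So the contribution of $\calS$ to the first integral is
\[
 -\frac{\delta'}\delta\int_{\calS}e_*+O(\tau^{-1})(\calE+\calN)=O(\tau^{-1})\calN .
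\]

Next,
\[
 \frac d{dt}\Big(R^{-2}\int\psi^2\Big)=O(\tau^{-1})\calN+2R^{-2}\int(\nabla w\cdot\nabla\psi+Vw\psi).
\]
By \eqref{crude}, the gradient term is $O(R^{-2}\eta^{-1})\calN=O(\tau^{-1})\calN$. The integral of $R^{-2}V|w\psi|$ over $\calS$ is
$O(\tau^{-1})\calE$. Outside $\calS$ we use $R^{-2}V|w\psi|\lesssim(\delta R)^{-1}(Vw^2+R^{-2}\psi^2)$.

It remains to add the terms $-\gamma\psi-(\lambda_f+1)w$ in the equation for $\psi$, and the source $G$. By \eqref{crude}, the former
contribute $O(\eta^{-1}+R^{-1}+\tau^{-1})\calN=O(\tau^{-1})\calN$. The latter contributes $O(\tau^{-C})\|Z\|_1\|G\|_1$. By \eqref{coerc},
\begin{equation}\label{gron}
 \Big|\frac{d\calQ}{dt}\Big|\le\frac C\tau\calQ+C\tau^{-C}\|Z\|_1\|G\|_1 .
\end{equation}

{\sl Step 4: conclusion.} We have $\|Z\|_1^2\lesssim\tau^{-1}\calQ$. So, for $M$ large, \eqref{gron} gives
$|d\calQ/dt|\le C_3\tau^{-1}\calQ+C_3\tau^{-C_3}g^2$. Since $\calQ(t_1)=0$, Gronwall's lemma yields
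\[
 \calQ(t)\le C_3\int_0^\tau(\tau/s)^{C_3}s^{-C_3}g(s)^2\,ds=O(\tau^\infty).
\]
This proves the theorem.\qed

\section{Exact solutions}\label{secexact}

\noindent{\bf Proof of Theorem~\ref{main}.}~~Let
\[
 k(t)=\int_t^Te^{\gamma(s-t)}E(s)\,ds,\qquad\text{so that } k_t+\gamma k=-E .
\]
The functions $k$ and $k_t$ are supported in $\{r\le r_1\}$ and are $O(\tau^\infty)$ in $C^3$. If $W=(w,\psi)$ solves
\begin{equation}\label{nonlin}
 w_t=-A\psi+k,\qquad \psi_t+\gamma\psi=Aw+f(\bu+w)-f(\bu),
\end{equation}
then $u=\bu+w$ solves \eqref{CH}.

{\sl Step 1: approximating problems.} Replace $k$ by $k_n=(1-\chi(n\tau))k$. This function vanishes for $\tau\le1/n$ and satisfies
the same bounds as $k$, uniformly in $n$. We solve the resulting system backward in time, with $W=0$ for $\tau\le1/n$, and we omit
the index $n$ on $W$.

The operator $(w,\psi)\mapsto(-A\psi,Aw)$ generates a group on $D(A)^2$. Since $f\in C^5$ and $H^2$ is an algebra, the other terms define a
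$C^2$ map of $(t,W)$ into $D(A)^2$, which is Lipschitz in $W$ on bounded sets. So there is a unique mild solution, and it continues as long as
$\|W\|_2$ stays bounded \cite[Ch.~6]{Pa}. The time translates of $W$ solve the translated equations with zero data, hence
depend in a $C^2$ way on the translation parameter. Thus $W$ is $C^2$ in time with values in $D(A)^2$. The functions $W$, $W_t$ and $W_{tt}$ have the
regularity required in Theorem~\ref{teolin}.

{\sl Step 2: uniform estimates.} We work on the largest interval $\{\tau\le\tau_*\}$, with $\tau_*\le\tau_0$, on which the solution exists and
\begin{equation}\label{boot}
 \|W\|_2\le\tau^{M_1}.
\end{equation}
Here $M_1$ is large and $\tau_0$ is small. All constants below are independent of $n$ and $\tau_*$, and they remain valid when $\tau_0$ is decreased.
We use the product rule $\|\phi_1\phi_2\|_{H^1}\lesssim\|\phi_1\|_{H^2}\|\phi_2\|_{H^1}$. We also use that, by Theorem~\ref{teoapp}(ii), the functions
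$N_i=f^{(i)}(\bu+w)-f^{(i)}(\bu)$ satisfy
\[
 \|N_i\|_{H^l}\le C\tau^{-C}\|w\|_{H^l},\qquad i=0,1,2,\quad l=1,2 .
\]

The pair $Z=W$ solves \eqref{lin} with $G=(k_n,N_0-f'(\bu)w)$, and
\[
 \|G_2\|_{H^1}\le C\tau^{-C}\|w\|_{H^2}\|w\|_{H^1}\le\tau^M\|W\|_1
\]
if $M_1$ is large. By Theorem~\ref{teolin}, $\|W\|_1=O(\tau^\infty)$.

The pair $Z=W_t$ solves \eqref{lin} with $G=\big(\partial_tk_n,\,N_1w_t+N_1\bu_t\big)$. Here $\|N_1w_t\|_{H^1}\le\tau^M\|W_t\|_1$, and
$\|N_1\bu_t\|_{H^1}=O(\tau^\infty)$ by the previous bound. So $\|W_t\|_1=O(\tau^\infty)$. Elliptic regularity in \eqref{nonlin} gives
$\|W\|_3=O(\tau^\infty)$. For small $\tau_0$ this improves \eqref{boot} strictly. Hence $\tau_*=\tau_0$ for all $n$.

The pair $Z=W_{tt}$ solves \eqref{lin} with $G_1=\partial_t^2k_n$ and
\[
 G_2=N_1w_{tt}+N_1\bu_{tt}+N_2\bu_t^2+f''(\bu+w)(2\bu_t+w_t)w_t .
\]
The only new term is $w_t^2$. The second equation in \eqref{nonlin}, differentiated once, gives $\|w_t\|_{H^2}\lesssim\|W_{tt}\|_1+O(\tau^\infty)$.
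Since $\|w_t\|_{H^1}=O(\tau^\infty)$, Theorem~\ref{teolin} applies again, possibly with a smaller $\tau_0$. With elliptic regularity we obtain
\begin{equation}\label{final}
 \|W_{tt}\|_1+\|W_t\|_3+\|W\|_5=O(\tau^\infty).
\end{equation}

If $f$ is a polynomial, $W$ is $C^\infty$ in time and we continue by induction on $l\ge3$. The source for $Z=\partial_t^lW$ consists of
$\partial_t^lk_n$, of $N_1\partial_t^lw$, and of products containing at least one factor $\partial_t^iw$ with $i<l$. At most one factor in each
product has $i=l-1$, and it is $O(\tau^\infty)$ in $H^1$. Those with $i\le l-2$ are $O(\tau^\infty)$ in $H^3$. So Theorem~\ref{teolin} applies with the
same $\tau_0$. By elliptic regularity, all derivatives of $W$ are $O(\tau^\infty)$.

{\sl Step 3: passage to the limit.} By \eqref{final}, a subsequence converges as $n\to\infty$, weakly star in the corresponding spaces and locally
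uniformly in $(t,x)$. The limit solves \eqref{nonlin} on $[T-\tau_0,T)$ and satisfies \eqref{final}. By the second equation in
\eqref{nonlin}, $Aw\in D(A)$. Since $\bu$ vanishes near $\partial\Omega$, interpolation shows that $u=\bu+w$ is a strong solution.
It is smooth if $f$ is a polynomial.

We have $\|u-\bu\|_{H^2}+\|u_t-\bu_t\|_{L^2}=O(\tau^\infty)$. So \eqref{rate} and \eqref{limit} follow from Theorem~\ref{teoapp}(ii) and (v).
To get \eqref{small} and $T<\varrho$, we choose $r_1$ small and then take as initial time an instant close to the blow-up time.
In the Neumann case, $\int_\Omega u_t$ is a multiple of $e^{-\gamma t}$. It tends to $0$ as $t\nearrow T$ by Theorem~\ref{teoapp}(v), so it vanishes identically.\qed

\begin{osse}
The damping plays no role in the construction. For $\gamma=0$, Theorem~\ref{main} gives blow-up for the Hamiltonian equation
$u_{tt}+\Delta^2u=\Delta f(u)$, that is, the defocusing generalized Boussinesq equation.
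\end{osse}

\begin{osse}
There is no conflict with \cite{GSSZ}, because our data are small in the energy norm but large in stronger norms. Theorem~\ref{main} shows
that, for these nonlinearities, no choice of $\epsilon>0$ makes all strong solutions global.
\end{osse}

\begin{osse}
The bound $p>5$ enters through the condition $\beta_*>2$. In the regime $\beta>2$ the interface is thin compared with the droplet, and in the
regime $\beta<\beta_*$ the energy of the core tends to zero. For $5<p<11$ we have solved \eqref{shoot} only for large $K$. In particular,
the nonlinearities $u^7-u$ and $u^9-u$ are not covered. The restriction on $\deg P$ is used for \eqref{lam1}, on which the accuracy of \eqref{Vstr} depends.
We make no claim about the stability of the collapse.
\end{osse}

\end{document}
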